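# Sharp exponents for codes, permutations and set systems with one forbidden distance

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

For $1\le d\le n$, let $M_q(n,d)$ be the largest size of a code in $[q]^n$ with no two words at Hamming distance $d$. Put $t=n-d$. Such a code is *$t$-avoiding*: no two distinct words agree in exactly $t$ coordinates. We write $\operatorname{agr}(x,y)$ for the number of agreements and $h$ for the binary entropy function in bits.

### Previous results

Improving on Frankl and Rödl [FR], Keevash and Long [KL] proved that
$$M_q(n,d)\le q^{(1-\delta)n}\qquad(\varepsilon n<d<(1-\varepsilon)n,\ \ d\text{ even if }q=2)\tag{1}$$
for some small $\delta=\delta(\varepsilon)>0$. They deduced the bound $(n!)^{1-\delta}$ for permutations. To our knowledge these are still the best general bounds in this range. Sharp results have needed one of three further assumptions.

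* **Small $t$.** Exact results are known for $q\ge3$ and fixed $t$ [KLLM], for $n,q\ge\operatorname{poly}(t)$ [INST], for $q=2$ and $t$ up to about $\sqrt n$ [B], and for permutations with $t\le cn/\log n$ [KLS].
* **Fixed length.** Frankl and Füredi [FF] give $M_q(n,d)=O_n(q^{\max(d-1,t)})$.
* **Prime powers.** The polynomial method [F, FW] applies when $d$ has a special arithmetic form. For example, $M_2(n,n/2)$ is known when $n/4$ is a prime power [F, IT]. For general $n$ divisible by $4$, the bound from [FR] is $1.99^n$.

### New results

We determine exponents for linear $t$, with no primality assumption.

**Theorem 1.** For every $\varepsilon>0$ there is $N$ such that for all $n,q\ge N$ and all $1\le d\le n$,
$$M_q(n,d)\le q^{\max(d,\,n-d)+\varepsilon n}.$$

This is sharp: a subcube has $q^{d-1}$ words, and a greedy code has at least $2^{-n}q^{n-d}$. For permutations the same constructions give $(d-1)!$ and $n!/(2^nn^d)$. Taking $q=n$, we conclude that **the largest subset of $S_n$ avoiding distance $d$ has size $(n!)^{\max(d,n-d)/n+o(1)}$.** So the optimal $\delta$ is $\varepsilon-o(1)$, both for permutations and for alphabets growing at any rate.

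**Theorem 2.** The following hold uniformly in $d$ as $n\to\infty$.

(a) If $d\ge0.43n$ is even, then $M_2(n,d)=2^{h(d/2n)n+o(n)}$.

(b) If $q\ge3$ is fixed and $t\le n/(2+2\ln(q-1))$, then $M_q(n,d)=q^n(q-1)^{-t}e^{o(n)}$.

In particular, $M_2(n,n/2)=(1.7547\ldots+o(1))^n$ for all $n$ divisible by $4$.

Part (a) implies a conjecture of Mubayi and Rödl [MR], which is the open problem that closes [KL]. They proved it for $\varepsilon n<l<n/5$ under the stronger assumption that a whole interval of length $n^{0.525}$ is forbidden.

**Theorem 3.** Let $0\le l=\lambda n\le n/2$. The largest family of subsets of $[n]$ in which no two members meet in exactly $l$ elements has size $2^{Tn+o(n)}$, where $T=\max\{h(\lambda),h(\frac{1-\lambda}2)\}$.

Finally, we find the best constant in (1) itself.

**Theorem 4.** There is an absolute $c>0$ such that (1) holds with $\delta=c\varepsilon$ for all $q\ge3$ and $n\ge n_0(\varepsilon)$. For every sufficiently small $\varepsilon$, the supremum of those $\delta$ for which (1) holds for all large $n$ and all $q\ge2$ is exactly $1-h(\frac{1-\varepsilon}2)$.

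We do not determine exact extremal sizes, nor the exponent for fixed $q$ outside the ranges of Theorem 2.

Several ideas are borrowed. Adding up distances with the help of primes comes from [KL], and splitting the alphabet at random is familiar from work on sunflowers. Conditioning two words on opposite sides of a block is as in Razborov's lower bound for disjointness. Lemma 9 is in the spirit of Rao and Yehudayoff's work on anti-concentration of inner products. Section 4 uses Marton-style sequential couplings and a decomposition akin to those of Austin and Eldan.

### Results used

**(P)** (Delsarte; Frankl [F].) Suppose the distances between distinct words of $G\subseteq[q]^m$ take at most $s$ values, or lie in $s$ nonzero classes modulo a prime. Then $|G|\le\sum_{i\le s}\binom mi(q-1)^i\le2^mq^s$.

**(FR)** (The two-family theorem of [FR].) There is $\sigma>0$ such that the following holds for large $s$. If $\mathcal F,\mathcal G\subseteq2^{[s]}$ and $|\mathcal F||\mathcal G|\ge e^{-\sigma s}4^s$, then every integer in $[s/8,3s/8]$ equals $|F\cap G|$ for some $F\in\mathcal F$, $G\in\mathcal G$.

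**(V)** Let $\Lambda'(x)=\ln x$ for prime $x$, and $0$ otherwise. For every $\xi>0$ there is a positive integer $W$ such that, for all large $N$,
$$\sup_\theta\Big|\sum_{j=0}^N\Big(\tfrac{\varphi(W)}W\Lambda'(Wj+1)-1\Big)e^{2\pi ij\theta}\Big|\le\xi N .$$
This is a standard consequence of Vinogradov's estimate and the Siegel–Walfisz theorem; see [GT, Theorem 7.2] with $s=1$.

Fixing a coordinate shows that $M_q(n,d)/q^n$ is non-increasing in $n$. We call this *shortening*. For a prime $p\le m$, shortening to length at most $2p-1$ and applying (P) gives
$$M_q(m,p)\le2^mq^{\max(p,m-p)}.\tag{2}$$

Asymptotic notation refers to a sequence of instances, and we pass to subsequences freely.

## 2. Large alphabets: proof of Theorem 1

The *meet* of two words is the partial word on which they agree.

**Lemma 5.** Suppose $N$ pairs of words in a $t$-avoiding code of length at most $n$ have distinct meets. Then at least $8^{-n}N$ of these meets have a common domain and form a $t$-avoiding code.

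*Proof.* At least $2^{-n}N$ meets have the same domain $F$. Let $(x^f,y^f)$ be the pair with meet $f$. Choose independent uniformly random sets $Q_j\subseteq[q]$ for $j\notin F$. Keep $f$ if $x^f_j\in Q_j$ and $y^f_j\notin Q_j$ for all $j\notin F$. Each meet is kept with probability at least $4^{-n}$. If $f\ne g$ are kept, then $x^f$ and $y^g$ are distinct and agree exactly where $f$ and $g$ do. ∎

Suppose Theorem 1 fails for a fixed $\varepsilon<1$ along a sequence with $n,q\to\infty$. Factors $2^{O(n)}$ are then $q^{o(n)}$. Write $\|G\|=\log_q|G|$ and $\beta=\varepsilon/2$.

Among all nonempty $t$-avoiding codes $G\subseteq[q]^m$ with $0\le m\le n$, choose one maximizing $\|G\|-\beta m$. Put $d'=m-t\le d$. Comparing $G$ with the counterexample gives
$$m\ge\|G\|\ge\max(d',t)+\beta n\ge m/2+\beta n.\tag{3}$$
In particular $d'\ge\beta n$. Call $G'\subseteq G$ *$\eta$-large* if $\|G'\|\ge\|G\|-\eta n-o(n)$.

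In the next two lemmas, $0<\eta\le\beta/4$ is fixed and $L=3\eta n/\beta$.

**Lemma 6.** Let $G'$ be $\eta$-large and let $I\subseteq[m]$ with $|I|\le m/2$. Then $G'$ contains at least $q^{\eta n}$ words that agree on $I$ and have pairwise distances less than $L$.

*Proof.* Let $N$ be the number of distinct meets of pairs in $G$ at distance at least $L$. These meets have length at most $m-L$. By Lemma 5 and the choice of $G$,
$$N\le8^nq^{\|G\|-3\eta n}.$$

Order the coordinates with $I$ first. Repeatedly choose a longest prefix shared by at least $q^{\eta n}$ remaining words of $G'$, and remove all words with that prefix. Stop once half of $G'$ has been removed.

By (3), $|G'|/2\ge q^{|I|+\eta n}$, so every chosen prefix covers $I$. Since the prefix is longest, each step removes at most $q^{\eta n+1}$ words. We therefore choose at least $q^{\|G\|-2\eta n-o(n)}>(m+1)N$ distinct prefixes. A meet extends at most $m+1$ prefixes, so some removed set contains no pair at distance at least $L$. ∎

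Let $\operatorname{Dist}(G')$ be the set of distances between distinct words of $G'$, and put $K=20/\beta$.

**Lemma 7.** If $G'$ is $\eta$-large, there are a $K\eta$-large set $G''\subseteq G'$ and a set of integers $D\subseteq[0,K\eta n]$ with
$$\operatorname{Dist}(G'')+D\subseteq\operatorname{Dist}(G').$$
Moreover, we can arrange whichever we wish of the following:

(a) $|D|\ge\eta n/2$;

(b) $0\in D$ and $\gcd D=1$.

*Proof.* (a) Let $D(x,U)$ be the set of distances from $x$ to the words of $G'$ that agree with $x$ outside $U$. Call $x\in G'$ *good* if $|D(x,U)|\ge\eta n/2$ for some $U$ with $|U|\le L$.

Suppose at least half the words are bad, and apply Lemma 6 to them. In the resulting set, pigeonhole on the set $U$ where a word differs from one fixed member, and then on $D(x,U)$. This leaves $q^{\eta n-o(n)}$ words with fewer than $\eta n/2$ distances among them, contradicting (P).

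So at least half the words are good. Let $G''$ be a largest class of good words with the same $U$, the same restriction $x_U$, and the same set $D=D(x,U)$. This loses a factor at most $q^{L+o(n)}$. Given $x,y\in G''$ and $a\in D$, we can change $x$ in exactly $a$ places of $U$ and stay in $G'$. Since $x_U=y_U$, this adds $a$ to the distance from $y$.

(b) Call a word of $G'$ *near* $x$ if its distance from $x$ is less than $L$. Let $I^+(x)$ be the set of $j$ for which two words near $x$ first differ from $x$ at $j$ and have different symbols there. Define $I^-(x)$ in the same way using last differences. We claim that $I^+(x)\cap I^-(x)\neq\emptyset$ for at least half of the words $x\in G'$.

Otherwise, by symmetry and pigeonholing, a $2^{-O(n)}$ fraction of $G'$ has $I^+(x)=I$ for one set $I$ with $|I|\le m/2$. For such an $x$ and $j\notin I$, the near words that first differ from $x$ at $j$ use at most one symbol at $j$. Choose random sets $Q_j\subseteq[q]$. Keep $x$ if, for all $j\notin I$, the set $Q_j$ contains $x_j$ but not this other symbol. Each $x$ is kept with probability at least $4^{-n}$, so some choice keeps an $\eta$-large set. By Lemma 6, two distinct kept words $x,y$ are near each other and agree on $I$. At their first difference $j$ we get both $y_j\in Q_j$ and $y_j\notin Q_j$. This proves the claim.

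If $j\in I^+(x)\cap I^-(x)$, choose near words $x'$ and $x''$ with $x'_j\ne x''_j$ whose first and last differences from $x$, respectively, are at $j$. If their distances from $x$ are $a$ and $b$, their distance from each other is $a+b-1$. The three words agree outside a set $U$ of size at most $2L$.

Pigeonhole on $U,x_U,x'_U,x''_U$ to obtain $G''$, losing a factor at most $q^{6L+o(n)}$. In any word of $G''$ we can substitute any of these three patterns on $U$ and stay in $G'$. So $D=\{0,a,b,a+b-1\}$ works. ∎

*Proof of Theorem 1.* Put $\eta_*=\beta/(8K^2)$, and take $W$ from (V) with $\xi=\eta_*/4$. Starting from $G$, apply Lemma 7(b) successively with $\eta=\eta_*K^{-W},\dots,\eta_*K^{-1}$. Let $E$ be the sum of the $W$ sets obtained. Then apply Lemma 7(a) with $\eta=\eta_*$ and $\eta=K\eta_*$, obtaining sets $D,D'$. We end with a $(\beta/8)$-large set $G^*$ such that
$$\operatorname{Dist}(G^*)+E+D+D'\subseteq\operatorname{Dist}(G),\qquad E+D+D'\subseteq[0,\beta n/4].$$

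Adding a set as in (b) strictly enlarges every proper nonempty subset of $\mathbb Z/W\mathbb Z$. Hence $E$ meets every residue class modulo $W$.

Put $N=\lfloor n/W\rfloor$. Restrict each of $D,D'$ to its most popular residue class, so that $|D|,|D'|\ge\eta_*N/2$. Choose $c\in E$ such that $d'-c-a-a'\equiv1\pmod W$ for all $a\in D$, $a'\in D'$. These numbers lie in $[1,n]$. By Fourier inversion, (V), Cauchy–Schwarz and Parseval,
$$\sum_{a\in D,\,a'\in D'}\tfrac{\varphi(W)}W\Lambda'(d'-c-a-a')\ge|D||D'|-\xi N\sqrt{|D||D'|}>0 .$$

So some $p=d'-c-a-a'$ is prime, and $d'-\beta n/4\le p\le d'$. By (3), $\|G^*\|\ge\max(p,m-p)+\beta n/2$, so (2) gives $p\in\operatorname{Dist}(G^*)$. Therefore $d'\in\operatorname{Dist}(G)$, which contradicts $G$ being $t$-avoiding. ∎

## 3. Typical agreements are attained exactly

In Sections 3–5, $q$ is fixed and $H$ is entropy in nats. For a distribution $p$ on $[q]$ and a set $A\subseteq[q]^m$, define the *deficiencies*
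$$\Delta(p)=\ln q-H(p),\qquad\Delta(A)=m\ln q-\ln|A|.$$
Write $\Delta(p,p')$ and $\Delta(A,B)$ for the average of the two deficiencies.

A pair $(p,p')$ is *$c$-flexible* if there are two-element sets $S,S'$ with $p\ge c$ on $S$, $p'\ge c$ on $S'$ and, when $q\ge3$, $|S\cap S'|=1$. It is *rigid* if it is $c$-flexible for no $c>0$. A rigid pair is of one of two kinds:

* **(R1)** one distribution is a point mass, or the supports are disjoint;
* **(R2)** $q\ge3$ and the two supports are the same two-element set.

In case (R1), every coupling has agreement probability $\langle p,p'\rangle$. Call a pair of reals $(\alpha,\beta)$ *admissible* if
$$\alpha+\beta\langle p,p'\rangle\le\Delta(p,p')\quad\text{for every rigid pair }(p,p').$$

An integer $r$ is *allowed* for $(A,B)$ if $q\ge3$, or if $q=2$ and all agreements between $A$ and $B$ have the parity of $r$.

**Lemma 8.** For every $c>0$ there is $\xi\in(0,1)$ such that the following holds for large $b$. Let $P=\bigotimes_{i\le b}(p_i\otimes p_i')$, where at least $cb$ of the pairs $(p_i,p_i')$ are $c$-flexible. Suppose $P(A\times B)\ge e^{-\xi b}$. Then every allowed $r$ within $\xi b$ of $\sum_i\langle p_i,p'_i\rangle$ is the agreement of a pair in $A\times B$.

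*Proof.* For each flexible $i$, write $p_i\otimes p_i'$ as a mixture in which the uniform law on $S_i\times S_i'$ has weight $c^2$. Reveal the set $J$ of coordinates that use this component, together with all symbols outside $J$.

By Hoeffding's inequality, with probability $1-e^{-\Omega_c(b)}$ we have $s:=|J|\ge c^3b/2$, and the conditional mean agreement is within $c^3b/100$ of $\sum_i\langle p_i,p'_i\rangle$. If $\xi$ is small, some such outcome gives $A\times B$ conditional probability at least $e^{-\xi b}/2$, and $r$ is within $s/20$ of the conditional mean. The corresponding sections of $A$ and $B$ are two families in $\{0,1\}^J$ whose densities have product at least $e^{-\xi b}/2$.

If $q\ge3$, encode the common symbol of $S_i$ and $S_i'$ as $1$. Agreement on $J$ becomes intersection size, and we need a value within $s/20$ of $s/4$.

If $q=2$, restrict the families to their most popular weights $w,w'$. For small $\xi$ these are within $s/20$ of $s/2$. An intersection of size $l$ gives agreement $s-w-w'+2l$ on $J$. The required $l$ is within $3s/40$ of $s/4$, and it is an integer because $r$ is allowed.

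In both cases (FR) applies once $\xi$ is small. ∎

The next lemma applies to sets of much smaller density.

**Lemma 9.** Fix an admissible $(\alpha,\beta)$ and $\varepsilon>0$, and let $m\to\infty$. Let $A,B\subseteq[q]^m$ and let $r$ be allowed. Suppose that a $1-o(1)$ fraction of the pairs in $A\times B$ have agreement $r+o(m)$, and that
$$\Delta(A,B)\le\alpha m+\beta r-\varepsilon m.$$
Then, for large $m$, some pair in $A\times B$ has agreement exactly $r$.

*Proof.* Let $X\in A$ and $Y\in B$ be independent and uniform, and let $k$ be a large constant. Order the coordinates at random and cut the order into $k$ nearly equal intervals. Choose one interval $V$ with probability proportional to its size $b$. Let $L$ and $R$ be the sets of coordinates before and after $V$.

Given $\Omega=(L,V,R,X_L,Y_R)$, the words $X$ and $Y$ remain independent. Let $p_i,p_i'$ be their conditional marginals for $i\in V$, and let $P$ be the product of these marginals. Let $\nu$ be the conditional law of $(X_V,Y_V)$.

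Let $\theta_j$ be the entropy of the $j$th coordinate of $X$ given the earlier ones, averaged over the order. The $\theta_j$ are non-increasing, lie in $[0,\ln q]$, and sum to $\ln|A|$. When $V$ occupies positions $j+1,\dots,j+b$, the mean of $\sum_{i\in V}H(p_i)$ is $b\theta_{j+1}$, and the mean conditional entropy of $X_V$ is $\theta_{j+1}+\dots+\theta_{j+b}$. The same holds for $Y$ in the reverse order. Summing over the intervals and telescoping gives
$$\mathbb E\,\frac1b\sum_{i\in V}\Delta(p_i,p_i')\le\frac{\Delta(A,B)}m,\qquad \mathbb E\,\frac{\mathrm{KL}(\nu\|P)}b\le\frac{4\ln q}k.\tag{4}$$
Also $\mathbb E\,b^{-1}\sum_{i\in V}\langle p_i,p_i'\rangle=\mathbb E\operatorname{agr}(X,Y)/m=r/m+o(1)$.

Hence $g(p,p')=\alpha+\beta\langle p,p'\rangle-\Delta(p,p')$ has mean at least $\varepsilon-o(1)$ over $\Omega$ and $i\in V$. This function is bounded, continuous, and nonpositive on rigid pairs. By compactness, all pairs with $g\ge\varepsilon/2$ are $c$-flexible for some $c>0$. After decreasing $c$, with probability at least $c$ there are at least $cb$ coordinates in $V$ that are $c$-flexible. Here $c$ does not depend on $k$. Take $\xi$ from Lemma 8.

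Given $\Omega$, define for $0\le u,v\le m$
$$A_u=\{x_V:x\in A,\ x_L=X_L,\ \operatorname{agr}(x_R,Y_R)=u\},$$
$$B_v=\{y_V:y\in B,\ y_R=Y_R,\ \operatorname{agr}(X_L,y_L)=v\}.$$
A pair in $A_u\times B_v$ extends to a pair in $A\times B$ with exactly $u+v$ further agreements.

Let $E$ be the union of all sets $A_u\times B_v$ of $P$-measure less than $e^{-\xi b}$, together with all pairs whose agreement differs from $\sum_i\langle p_i,p'_i\rangle$ by more than $\xi b/2$. For large $m$,
$$P(E)\le(m+1)^2e^{-\xi b}+2e^{-\xi^2b/2}\le e^{-\xi^2b/3}.$$
The standard inequality $\nu(E)\ln(1/P(E))\le\mathrm{KL}(\nu\|P)+\ln2$ and (4) give
$$\Pr[(X_V,Y_V)\in E]\le\frac{12\ln q}{k\xi^2}+o(1).$$
This is less than $c/2$ when $k$ is large.

So some outcome has at least $cb$ flexible coordinates, has $(X_V,Y_V)\notin E$, and satisfies $|\operatorname{agr}(X,Y)-r|\le\xi b/2$. Put $u=\operatorname{agr}(X_R,Y_R)$ and $v=\operatorname{agr}(X_L,Y_L)$. Since $(X_V,Y_V)\in (A_u\times B_v)\setminus E$, Lemma 8 applies to $A_u,B_v$ with target $r-u-v$. ∎

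## 4. Moving the typical agreement

We now construct a process in which the typical agreement changes in small steps.

### Cells

Let $\phi(x)\in\{0,1\}^{[n]\times[q]}$ be the indicator vector of a word $x$, so that $\langle\phi(x),\phi(y)\rangle=\operatorname{agr}(x,y)$. For nonempty $A\subseteq[q]^n$, let $\mu(A)$ be the mean of $\phi$ on $A$. Then $|\mu(A)|^2\le n$. Put
$$\Psi(A)=\ln|A|+n^{-1/4}|\mu(A)|^2 .$$
For every $A$, fix a partition that maximizes the size-weighted average of $\Psi$, and call its parts *cells*. This average is at least $\Psi(A)$.

Let $A$ be a cell and let $E\subseteq A$ have relative size $\pi>0$. Splitting off $E$ lowers the average of $\ln|\cdot|$ by at most $\pi\ln(e/\pi)$. It raises the average of $|\mu|^2$ by at least $\pi|\mu(E)-\mu(A)|^2$. By maximality,
$$|\mu(E)-\mu(A)|^2\le n^{1/4}\ln(e/\pi).$$
So for any vector $w$ with $|w|\le\sqrt n$, the set of $x\in A$ with $\langle\phi(x)-\mu(A),w\rangle\ge n^{3/4}$ has relative size at most $e^{1-n^{1/4}}$.

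Now let $x,y$ be independent and uniform in cells $A,B$. Apply this bound to $A$ with $w=\pm\phi(y)$, and to $B$ with $w=\pm\mu(A)$. We get
$$\Pr\big[\,|\operatorname{agr}(x,y)-\langle\mu(A),\mu(B)\rangle|>2n^{3/4}\big]\le4e^{1-n^{1/4}}.\tag{5}$$

### The process

Let $C\subseteq[q]^n$ be $t$-avoiding. If $q=2$, assume that $d$ is even and pass to the larger weight-parity class of $C$. Choose a cell $A_0=B_0$ of $C$ with $\Psi(A_0)\ge\Psi(C)$. With $\Delta_0=\Delta(A_0)$, we have
$$|C|\le q^ne^{-\Delta_0+o(n)}.\tag{6}$$

Step $i$, for $i=1,\dots,n$, is as follows.

1. Let $p_i,p_i'$ be the laws of coordinate $i$ in $A_{i-1},B_{i-1}$. Draw $(X_i,Y_i)$ from a coupling of these laws, to be specified later.
2. Restrict $A_{i-1}$ to the words with $x_i=X_i$, and $B_{i-1}$ to those with $y_i=Y_i$.
3. Independently choose cells $A_i,B_i$ of the two restricted sets, with probabilities proportional to size.

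Let $a_i=|\{j\le i:X_j=Y_j\}|$ and $\Phi_i=\langle\mu(A_i),\mu(B_i)\rangle$. Let $\Delta_i=\Delta(A_i,B_i)$, where the two sets are viewed in $[q]^{n-i}$.

**Lemma 10.** With probability $1-o(1)$, the following hold uniformly in $i$:

(i) $|\Phi_i-\Phi_{i-1}|\le3n^{3/4}$;

(ii) $a_i=\sum_{j\le i}\Pr(X_j=Y_j\mid\text{past})+o(n)$;

(iii) $\Delta_i=\Delta_0-\sum_{j\le i}\Delta(p_j,p_j')+o(n)$.

*Proof.* (i) Condition on the past, perform step $i$, and draw $(x,y)$ uniformly from $A_i\times B_i$. A given pair arises with probability at most $1/(p_i(x_i)|A_{i-1}||B_{i-1}|)$. Also $p_i(X_i)<n^{-3}$ with probability at most $qn^{-3}$. By (5), the event $|\operatorname{agr}(x,y)-\Phi_{i-1}|>2n^{3/4}$ therefore has probability $O(n^{-3})$. Given any $A_i,B_i$ violating (i), this event has probability at least $n^{-1/4}$. A union bound over $i$ proves (i).

(ii) and (iii). Write $\ln|A_i|=\ln|A_{i-1}|+\ln p_i(X_i)-\ell_i$, where $\ell_i\ge0$ is the loss from choosing a cell. The definition of cells and Jensen's inequality give
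$$\mathbb E\,\ell_i\le n^{-1/4}\,\mathbb E\big(|\mu(A_i)|^2-|\mu(A_{i-1})|^2\big).$$
Thus $\mathbb E\sum_i\ell_i\le n^{3/4}$, and likewise for the sets $B_i$. Markov's inequality controls these losses. The remaining errors are martingales whose increments have variance $O_q(1)$, and Doob's inequality controls those. ∎

**Lemma 11.** Fix an admissible $(\alpha,\beta)$. If (i) holds and $t$ lies between $\Phi_0$ and $\Phi_j$, then for some $i\le j$,
$$\Delta_i\ge\alpha(n-i)+\beta(t-a_i)-o(n).$$

*Proof.* Choose $i\le j$ with $|\Phi_i-t|\le3n^{3/4}$, and suppose the inequality fails by $\varepsilon n$ for a fixed $\varepsilon>0$. Since $\Delta_i\ge0$ and $|t-a_i|\le n-i+o(n)$, we have $n-i=\Omega(n)$. By (5), Lemma 9 applies to $A_i,B_i\subseteq[q]^{n-i}$ with the allowed target $t-a_i$. It gives two words of $C$ with agreement $t<n$, a contradiction. ∎

**Lemma 12.** Fix an admissible $(\alpha,\beta)$. Suppose every pair $(p,p')$ has a coupling $(X,Y)$ with $\alpha+\beta\Pr(X=Y)\le\Delta(p,p')$. If $\beta(\Phi_0-t)\ge0$, then
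$$\Delta_0\ge\alpha n+\beta t-o(n).$$

*Proof.* Run the process with these couplings, and take an outcome satisfying Lemma 10. For all $i$,
$$\Delta_0\ge\Delta_i+\alpha i+\beta a_i-o(n).$$
If $\beta(\Phi_n-t)\ge0$, take $i=n$ and use $\Phi_n=a_n$. Otherwise $t$ lies between $\Phi_0$ and $\Phi_n$, and we take $i$ from Lemma 11. ∎

## 5. Proof of Theorem 2

**Lower bounds.** For (a), take a ball of radius $d/2-1$.

For (b), use the Ahlswede–Khachatrian anticode. Put $r=\lfloor t/(q-2)\rfloor$, and take all words with at most $r$ symbols other than $1$ among the first $t+2r+1$ coordinates. Any two of them agree in more than $t$ places. By Stirling's formula their density is at least
$$\binom{t+2r}r(q-1)^rq^{-t-2r-1}=(q-1)^{-t}e^{-o(n)}.$$

**Upper bounds.** We may assume that $d/n$ converges. By (6), it suffices to bound $\Delta_0$ from below.

**Case 1: $\Phi_0\ge t$.** For fixed $z\ge q-1$, put
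$$\beta=\ln z\ge0,\qquad\alpha=-\ln\frac{z+(q-1)/z}q\le0.$$
Gibbs' inequality states that $H(p)+\sum_a p(a)f(a)\le\ln\sum_ae^{f(a)}$. Taking $f=\beta$ at one symbol $a$ and $f=-\beta$ elsewhere gives $\alpha+\beta(2p(a)-1)\le\Delta(p)$. Hence
$$\alpha+\beta\omega\le\Delta(p,p'),\qquad\text{where }\omega=\max\{0,\ \max_a(p(a)+p'(a)-1)\}.$$

There is a coupling with agreement probability $\omega$. If $p(a)+p'(a)\ge1$ for some $a$, couple so that at least one variable always equals $a$. Otherwise Hall's theorem gives a coupling that never agrees. This verifies the coupling hypothesis of Lemma 12, and also admissibility for (R1).

If $q=2$, Lemma 12 gives $|C|\le(z+1/z)^nz^{-t}e^{o(n)}$. Taking $z^2=\lim(2n-d)/d$ gives the bound in (a).

If $q\ge3$, take $z=q-1$, so that $\alpha=0$. For $p$ supported on two points, Gibbs' inequality gives $H(p)+\beta\max_ap(a)\le\ln(e^\beta+1)=\ln q$. Since $|p|^2\le\max_ap(a)$, this yields $\beta|p|^2\le\Delta(p)$. As $\langle p,p'\rangle\le(|p|^2+|p'|^2)/2$, admissibility holds for (R2) as well. Lemma 12 gives $\Delta_0\ge t\ln(q-1)-o(n)$.

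**Case 2: $\Phi_0<t$ and $q\ge3$.** Take $(\alpha,\beta)=(\frac12,-1)$. Compare $p$ and $p'$ with the uniform law using Pinsker's inequality. Their maximal coupling then satisfies $\Pr(X\ne Y)\le\sqrt{2\Delta(p,p')}$, so
$$\Delta(p,p')\ge\tfrac12\big(1-\Pr(X=Y)\big)^2\ge\tfrac12-\Pr(X=Y).$$
This gives the coupling hypothesis and admissibility for (R1).

For (R2), write the two laws as $(1\pm a)/2$ and $(1\pm b)/2$. Then
$$\Delta(p,p')+\langle p,p'\rangle\ge\frac{a^2+b^2}4+\frac{1+ab}2\ge\frac12.$$
Lemma 12 and the hypothesis on $t$ now give $\Delta_0\ge n/2-t-o(n)\ge t\ln(q-1)-o(n)$.

**Case 3: $\Phi_0<t\le0.57n$ and $q=2$.** Since $h(0.215)=0.7509\ldots>3/4$, it suffices to prove that $\Delta_0\ge\frac n4\ln2-o(n)$. We may assume $\Delta_0\le\frac n4\ln2$.

By subadditivity, we can order the coordinates so that the first $j=\lceil n/2\rceil$ carry at least half the entropy of a uniform word of $A_0$. The prefix of such a word has the same law as $(X_1,\dots,X_j)$. The trajectory $(X_1,A_1,\dots,X_j,A_j)$ has entropy $\sum_{i\le j}\mathbb E(H(p_i)+\ell_i)$. Therefore
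$$\sum_{i\le j}\mathbb E\,\Delta(p_i)\le\Delta_0/2+o(n).\tag{7}$$

Couple using independent uniform variables $U_i\in[0,1]$: set $X_i=1$ when $U_i\le p_i(1)$, and $Y_i=1$ when $U_i\le p_i'(1)$. Given $U=(U_i)$, the two trajectories are independent and identically distributed.

For independent copies $Z,Z'$ of a variable with quantile function $F$, Cauchy–Schwarz gives
$$\mathbb E|Z-Z'|=2\int_0^1(2u-1)\big(F(u)-\tfrac12\big)\,du\le\sqrt{\tfrac43\,\mathbb E(Z-\tfrac12)^2}.$$
Apply this given $U$, and use Jensen's inequality and Pinsker's bound $\Delta(p)\ge2(p(1)-\frac12)^2$. We obtain
$$\Pr(X_i\ne Y_i)=\mathbb E|p_i(1)-p_i'(1)|\le\sqrt{\tfrac23\,\mathbb E\,\Delta(p_i)}.$$
By (7) and Cauchy–Schwarz, the expected number of disagreements in the first $j$ coordinates is at most $n\sqrt{(\ln2)/24}+o(n)<0.17n$.

For a later coordinate with marginals $p,p'$ in $A_j,B_j$, we have $\mathbb E\langle p,p'\rangle=\mathbb E\,|\mathbb E(p\mid U)|^2\ge\frac12$. Thus $\mathbb E\,\Phi_j\ge0.58n$. Since $\Phi_j\le n$, the event $\Phi_j\ge t$ has probability bounded away from zero. Choose such an outcome that also satisfies Lemma 10.

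Every rigid binary pair includes a point mass, so $(\frac12\ln2,0)$ is admissible. By (iii) and Lemma 11, for some $i\le j$,
$$\Delta_0\ge\Delta_i-o(n)\ge\tfrac{n-i}2\ln2-o(n)\ge\tfrac n4\ln2-o(n).\qquad∎$$

## 6. Proof of Theorem 3

For the lower bound, take all sets of size less than $l$, or all sets of size more than $(n+l)/2$.

For the upper bound, note that $T\ge h(1/3)>11/12$. It suffices to bound a family $\mathcal A$ of sets of one size $k=xn$, and we may assume $h(x)>T$. Then
$$\lambda<x<1-\lambda,\qquad\frac{1-\lambda}2<x<\frac{1+\lambda}2.$$
Put $s=k-l$ and $m=n-l-2s$. These inequalities give
$$0<s<\frac{n-l}2,\qquad l>\frac{n-2s}3,\qquad m>\frac{n-3s}2.\tag{8}$$

As a binary code, $\mathcal A$ avoids distance $2s$. If $s\ge0.215n$, Theorem 2(a) gives $|\mathcal A|\le2^{h(s/n)n+o(n)}\le2^{Tn+o(n)}$.

Otherwise, let $u\le\min(l,m,5s/4)$ be a nonnegative integer. Choose random disjoint sets of sizes $l-u$ and $m-u$, and consider the members of $\mathcal A$ that contain the first and miss the second. They form a family in the middle layer of a cube of dimension $2(u+s)$, and its expected density in that layer is $|\mathcal A|/\binom nk$. This family avoids distance $2s$, which is at least $4/9$ of the dimension. Theorem 2(a) gives
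$$\log_2|\mathcal A|\le h(x)n-2(u+s)\Big(1-h\Big(\frac s{2(u+s)}\Big)\Big)+o(n).\tag{9}$$

If $n/6<s<0.215n$, then (8) permits $u=\lfloor4s/5\rfloor$. Since $3.6\,(1-h(5/18))=0.53\ldots>1/2$, the right side of (9) is at most $n-s/2+o(n)\le11n/12+o(n)$.

If $s\le n/6$, then (8) permits $u=\lfloor5s/4\rfloor$. Since $4.5\,(1-h(2/9))=1.06\ldots>1$, the right side of (9) is at most $(h(x)-x+\lambda)n+o(n)$. The function $h(x)-x$ is maximal at $1/3$ and decreases thereafter. So $h(x)-x+\lambda$ is at most $h(\lambda)$ when $\lambda\ge1/3$, and at most $h(1/3)$ when $\lambda\le1/3$. Both values are at most $T$. ∎

## 7. Proof of Theorem 4

First let $q\ge3$. By shortening, it suffices to prove $M_q(n,d)\le q^{n-ct}$ when $\varepsilon n\le t\le d$ and $n\ge n_0(\varepsilon)$. Let $K$ be a large absolute constant.

Suppose $\ln q\le Kn/t$. Then $q$ is bounded in terms of $\varepsilon$. Shorten until the forbidden agreement is
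$$t'=\min\{t,\lfloor d/(2+2\ln q)\rfloor\}\ge\lfloor t/(8K)\rfloor.$$
Theorem 2(b) bounds the density by $(q-1)^{-t'}e^{o(n)}\le q^{-t'/2+o(n)}$, which suffices.

Suppose $\ln q>Kn/t$, and that a $t$-avoiding code has at least $q^{n-t/10}$ words. Then at least $\frac12q^{1.9t}$ prefixes of length $2t$ each have at least $\frac12q^{n-2.1t}$ extensions. By (P), a code of diameter $s$ has at most $2^nq^s$ words. As $K$ is large, each such prefix therefore has two extensions, possibly equal, with at most $t/5$ further agreements.

These pairs have distinct meets. Lemma 5 gives a $t$-avoiding code of length between $2t$ and $2.2t$, with at least $\frac128^{-n}q^{1.9t}\ge q^{1.8t}$ words. But $q\ge e^{2K}$ and $t$ is large, so Theorem 1 bounds its size by $q^{1.5t}$. This contradiction proves the first assertion.

Now let $q=2$. For even $d$ with $0.43n\le d<(1-\varepsilon)n$, Theorem 2(a) gives exponent at most $h(\frac{1-\varepsilon}2)+o(1)$, with equality when $d/n\to1-\varepsilon$. For even $d$ with $\varepsilon n<d<0.43n$, shorten to length $2d$. Theorem 2(a) then bounds the density by $2^{-2d(1-h(1/4))+o(n)}\le2^{-\varepsilon n/3}$.

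Finally, $1-h(\frac{1-\varepsilon}2)=O(\varepsilon^2)$, which is less than $\min(c,1/3)\,\varepsilon$ for small $\varepsilon$. This proves the second assertion. ∎
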